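\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\Par}{\mathrm{Parity}}
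\newcommand{\Rel}{\mathrm{Relation}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator*{\pr}{\mathbf{Pr}}
\DeclareMathOperator{\re}{Re}

\title{Moment Matching Implies Computational Hardness:\\ From Sparse Parities to Non-Gaussian Component Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many Statistical Query (SQ) lower bounds, including those for Gaussian mixtures and for list-decodable linear regression, come from one construction: a distribution that matches $m$ moments with $\cN(0,1)$ is hidden along an unknown direction of $\R^d$. We give a general reduction that turns this construction into a lower bound against all algorithms. Assume that learning $r$-sparse parities with noise takes time $n^{\Omega(r)}$. Then detecting the hidden direction takes time $d^{\Omega(m)}$ for \emph{every} moment-matching distribution whose density ratio has bounded variation, once it is mixed with the Gaussian so as to have weight $1/\polylog(d)$.

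It follows that learning mixtures of $k$ Gaussians to error $1/\polylog(d)$ takes time $d^{\Omega(k)}$ for every large constant $k$. Earlier reductions needed $(\log d)^{\Omega(1)}$ components. Assuming instead that Learning with Errors (LWE) is exponentially hard, we rule out polynomial time for $\omega(\log\log d)$ components. A separate reduction from LWE gives a $d^{\poly(1/\alpha)}$ time lower bound for list-decodable linear regression with inlier fraction $d^{-1/4}\le\alpha\le(\log d)^{-0.6}$.
\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

Several basic problems of high-dimensional statistics can be solved from polynomially many samples, but have no known polynomial-time algorithm. One example is learning a mixture of $k$ Gaussians on $\R^d$ to total variation error $\eps$. Here $\poly(k,d,1/\eps)$ samples suffice, while the algorithm of Moitra and Valiant~\cite{MV10} runs in time $(d/\eps)^{f(k)}$ for a growing function $f$. Another example is linear regression when most of the data are outliers.

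\begin{definition}[List-Decodable Linear Regression]\label{def:ld}
For $\beta\in\R^d$ and $\sigma>0$, let $D_\beta$ be the law of $(x,\ip{\beta}{x}+\sigma Z)$, where $x\sim\cN(0,I_d)$ and $Z\sim\cN(0,1)$ are independent. The algorithm receives i.i.d.\ samples from $\alpha D_\beta+(1-\alpha)D'$, where $D'$ is arbitrary, and must output a list containing a vector close to $\beta$.
\end{definition}

The algorithms of~\cite{KKK19,RY20} solve this problem in time $d^{\poly(1/\alpha)}$, although $\poly(d/\alpha)$ samples suffice~\cite{DKPPS21}.

In both cases, the main evidence that the exponent must grow comes from the Statistical Query (SQ) model, in which an algorithm sees only approximate expectations. Diakonikolas, Kane and Stewart~\cite{DKS17} proved an SQ lower bound of $d^{\Omega(k)}$ for mixtures. Diakonikolas, Kane, Pensia, Pittas and Stewart~\cite{DKPPS21} proved one of $d^{\Omega(1/\sqrt\alpha)}$ for list-decodable regression. Both proofs take a univariate distribution $A$ that shares its first $m$ moments with $\cN(0,1)$, place it along a hidden direction, and make the other directions Gaussian. In~\cite{DKPPS21} the distribution $A=A_y$ also depends on a label $y$. We study the resulting testing problem, written in terms of density ratios. Let $\phi$ denote the standard Gaussian density.

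\begin{definition}[Admissible Functions]\label{def:adm}
A function $g:\R\to[-1,1]$ is \emph{$m$-admissible} if its total variation is at most $1$ and $\E_{Z\sim\cN(0,1)}[g(Z)Z^j]=0$ for $j=0,1,\dots,m$.
\end{definition}

\begin{problem}[Non-Gaussian Component Analysis with Labels]\label{prob:ngca}
Let $R$ be a distribution on labels, let $g_y$ be $m$-admissible for every label $y$, and let $\delta\in(0,1]$. Given i.i.d.\ samples $(x,y)$ with $x\in\R^d$ and $y\sim R$, distinguish between the following cases.
\begin{itemize}
\item \emph{Null:} $x\sim\cN(0,I_d)$, independently of $y$.
\item \emph{Planted:} a unit vector $v$ is drawn once, uniformly at random. Given $y$, the vector $x$ has density $(1+\delta g_y(\ip{v}{x}))\phi(x)$.
\end{itemize}
We assume that $R$ can be sampled, and $g_y(z)$ evaluated, in time $\poly(d)$.
\end{problem}

Suppose that $A$ matches $m$ moments with $\cN(0,1)$, and that $A/\phi-1$ has supremum norm and total variation at most $B\ge1$. Then $g=(A/\phi-1)/B$ is $m$-admissible, and the law along $v$ is $(1-\delta/B)\cN(0,1)+(\delta/B)A$. The unlabeled problem is the case of a single label.

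An SQ lower bound does not constrain algorithms that inspect individual samples. Lower bounds against all algorithms are known for special choices of $A$, supported near an arithmetic progression, through the continuous Learning with Errors problem~\cite{BRST21,GVV22}. Those instances can be solved in polynomial time when the number of components is constant. Gupte, Vafa and Vaikuntanathan~\cite[Section~1.4]{GVV22} therefore left open whether mixtures can be learned in time such as $2^{k^2}\poly(d)$, and asked whether the instances of~\cite{DKS17} can be proved hard by a reduction. We address the general form of this question:
\begin{center}
\emph{Does matching $m$ moments force running time $d^{\Omega(m)}$ for all algorithms,\\ under a standard hardness assumption?}
\end{center}

We use two assumptions, each on its own. The first is a long-standing one in learning theory (see, e.g.,~\cite{FGKP09,KK14}). The best known algorithms improve on exhaustive search only by a constant factor in the exponent~\cite{Val15}.

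\begin{hypothesis}[Sparse Parity with Noise]\label{hyp:lspn}
There are constants $c>0$ and $\eta\in(0,1/2)$ such that the following holds for every sufficiently large integer $r$. No randomized algorithm running in time $O(n^{cr})$ recovers every $r$-element set $S\subseteq[n]$, with probability $2/3$, from examples $(a,b)$ in which $a\in\{\pm1\}^n$ is uniform and $b$ is $\prod_{j\in S}a_j$, negated independently with probability $\eta$.
\end{hypothesis}

The second says that Learning with Errors~\cite{Reg09} with polynomial parameters takes exponential time, as all known attacks do~\cite{HKM18}. We fix particular polynomials for convenience. Let $\T=\R/\Z$.

\begin{hypothesis}[Exponential LWE]\label{hyp:lwe}
Let $q=\ell^5$ and $\varsigma=\ell^{-4}$. For a uniform secret $u\in\Z_q^\ell$, an LWE sample is a pair $(a,\ip{a}{u}/q+e)\in\Z_q^\ell\times\T$, with $a$ uniform and $e\sim\cN(0,\varsigma^2)$. There is $c>0$ such that, for all large $\ell$, no non-uniform algorithm running in time $2^{c\ell}$ distinguishes LWE samples from uniform samples with advantage $2^{-c\ell}$.
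\end{hypothesis}

\subsection{Our Results}

Our main result answers the question positively when the signal $\delta$ is inverse polylogarithmic.

\begin{theorem}[Hardness of Moment Matching]\label{thm:main}
There is an absolute constant $C$ such that the following holds for every instance of Problem~\ref{prob:ngca} with $\delta\le(\log d)^{-Cm}$.
\begin{enumerate}[label=(\alph*)]
\item Under Hypothesis~\ref{hyp:lspn}, if $m$ is a sufficiently large constant, every algorithm for the problem needs time $d^{\Omega(m)}$.
\item Under Hypothesis~\ref{hyp:lwe}, if $m=\omega(\log\log d)$ and $m=O(\sqrt{\log d})$, every algorithm for the problem needs time $d^{\Omega(m/\log\log d)}$.
\end{enumerate}
\end{theorem}

Both parts follow from an unconditional reduction, Theorem~\ref{thm:reduction}, which shows that matching $4r-3$ moments is at least as hard as $r$-sparse parity. The hidden distribution needs no arithmetic structure, and the number of samples is limited only by the running time. The exponent in part~(a) is optimal up to a constant factor: for a fixed $g$ with $\E[g(Z)Z^{m+1}]\ne0$, estimating the moment tensor of order $m+1$ solves the problem in time $d^{O(m)}/\delta^2$.

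We apply the theorem to the Gaussian quadrature construction of~\cite{DKS17}. A \emph{learner with error $\eps$} outputs, with probability $0.9$, a density within total variation distance $\eps$ of the target. This density need not be a mixture, but it must be possible to evaluate it within the learner's running time.

\begin{corollary}[Gaussian Mixtures]\label{cor:gmm}
There is an absolute constant $C'$ such that learning mixtures of $k$ Gaussians on $\R^d$ with error $\eps=(\log d)^{-C'k}$ needs
\begin{enumerate}[label=(\alph*)]
\item time $d^{\Omega(k)}$ under Hypothesis~\ref{hyp:lspn}, for every sufficiently large constant $k$;
\item time $d^{\Omega(k/\log\log d)}$ under Hypothesis~\ref{hyp:lwe}, if $k=\omega(\log\log d)$ and $k=O(\sqrt{\log d})$.
\end{enumerate}
In particular, under Hypothesis~\ref{hyp:lspn} no learner runs in time $f(k)\,(d/\eps)^{o(k)}$, for any function $f$.
\end{corollary}

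Table~\ref{tab:gmm} compares this with earlier lower bounds.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
Result & Assumption or model & Components & Error & Lower bound\\
\midrule
\cite{DKS17} & SQ algorithms only & constant or growing & constant & $d^{\Omega(k)}$\\
\cite{BRST21} & lattice problems & about $\sqrt d$ & constant & $d^{\omega(1)}$\\
\cite{GVV22} & subexponential LWE & $(\log d)^{1+\Omega(1)}$ & constant & $d^{\omega(1)}$\\
Corollary~\ref{cor:gmm}(b) & exponential LWE & $\omega(\log\log d)$ & $d^{-o(1)}$ & $d^{\Omega(k/\log\log d)}$\\
Corollary~\ref{cor:gmm}(a) & sparse parity & constant & $1/\polylog(d)$ & $d^{\Omega(k)}$\\
\bottomrule
\end{tabular}
\caption{Lower bounds for learning mixtures of $k$ Gaussians. For learners restricted to $\polylog(d)$ samples, \cite{GVV22} also reach roughly $\sqrt{\log d}$ components.}
\label{tab:gmm}
\end{table}

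The labeled case applies to single-index models. In such a model $x\sim\cN(0,I_d)$, and the label is $y$ with probability $p_y(\ip{v}{x})$. Its \emph{generative exponent} is the least $k\ge1$ such that $\E[\He_k(\ip{v}{x})\mid y]$ is not identically zero, where $\He_k$ is the $k$-th Hermite polynomial. Damian, Pillaud-Vivien, Lee and Bruna~\cite{DPLB24} showed that this exponent governs the complexity of SQ and low-degree algorithms.

\begin{corollary}[Single-Index Models]\label{cor:sim}
Fix a single-index model with finitely many labels, efficiently computable functions $p_y$ of bounded variation, and a sufficiently large generative exponent $k$. Keep each label with probability $(\log d)^{-Ck}$, and otherwise replace it by an independent copy. Under Hypothesis~\ref{hyp:lspn}, finding a unit vector $\hat v$ with $|\ip{\hat v}{v}|\ge1/2$ with probability $0.9$ needs time $d^{\Omega(k)}$.
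\end{corollary}

The regression instances of~\cite{DKPPS21} have density ratios that are not uniformly bounded, so Theorem~\ref{thm:main} does not cover them. We complement it with a direct reduction for that problem, which uses more standard tools.

\begin{theorem}[List-Decodable Linear Regression]\label{thm:ldlr}
Assume Hypothesis~\ref{hyp:lwe}, and let $d^{-1/4}\le\alpha\le(\log d)^{-0.6}$. Consider an algorithm that, whenever $\|\beta\|=1$ and $\sigma\le\alpha^2$, returns with probability $0.9$ a list containing a vector within distance $1/4$ of $\beta$. Its running time is at least
\[
\exp\Big(\Omega\Big(\frac{\sqrt{\log d}}{\alpha\log(1/\alpha)}\Big)\Big).
\]
\end{theorem}

This bound is $d^{\poly(1/\alpha)}$ throughout the stated range, so no algorithm runs in time $\poly(d/\alpha)$. It exceeds $d^{1/\sqrt\alpha}$ once $\alpha\le(\log d)^{-1.1}$.

\begin{remark}[What Remains Open]
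We do not prove Theorem~\ref{thm:main} for constant $\delta$, Corollary~\ref{cor:gmm} for constant $\eps$, or Theorem~\ref{thm:ldlr} for constant $\alpha$. Our bounds also concern total running time. The SQ bounds make the further prediction that much more time does not help when there are few samples, and we do not establish this.
\end{remark}

\subsection{Overview of Techniques}

A sample of the parity problem can be viewed as an $r\times n$ table of random signs in which the product of $r$ hidden entries, one in each row, is biased. Replace every sign by a Gaussian vector that is slightly tilted according to the sign. The result is a Gaussian whose density is perturbed by a product $f_1(x_1)\cdots f_r(x_r)$. Here $x_1,\dots,x_r$ are the projections onto $r$ hidden orthogonal subspaces, and we may choose any bounded mean-zero functions $f_c$. Call a combination of such products \emph{simple}. For $r\ge2$, a nonzero function $g(\ip{v}{x})$ is never simple. Indeed, a simple function vanishes when any one of the subspaces is integrated out, and this happens to $g(\ip{v}{x})$ only if $v$ lies in that subspace.

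Our first idea is to use the parity problem twice, in two different coordinate systems. We write
\[
g(\ip{v}{x})\approx P(x)+Q(x),
\]
where $P$ is simple for subspaces $W_1,\dots,W_r$ orthogonal to $v$, and $Q$ is simple for other subspaces $V_1,\dots,V_r$. The first reduction chooses $v$ itself, so it can generate the term $g$. It uses the parity instance to show that the densities $1+\delta g$ and $1+\delta(g-P)$ are indistinguishable. The second reduction does not know $v$, and shows that $1+\delta Q$ and $1$ are indistinguishable. After a random rotation, the two intermediate distributions are statistically close.

To find $P$ and $Q$, we use the Hermite expansion to reduce to a question about polynomials. We must write $\ip{v}{x}^{m+1}$ as a sum of products of linear forms, so that each product has a factor from every $W_a$ or a factor from every $V_b$. This would be easy if $v\in W_a+V_b$ for all $a$ and $b$. We would expand the factors one at a time, increasing $a$ when we choose the term in $W_a$ and increasing $b$ when we choose the term in $V_b$. After $2r-1$ steps, one of the two families would be exhausted.

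Such subspaces do not exist. If $v=p+q=p'+q'$ with $p\in W_1$, $p'\in W_2$, $q\in V_1$ and $q'\in V_2$, then
\[
0=\ip{q}{q'}=\ip{v-p}{v-p'}=1 .
\]
Our second idea is that this obstruction can be avoided for the \emph{square} of $\ip{v}{x}$, up to an exponentially small error. We construct vectors $u_0=v,u_1,\dots,u_L$ with $\|u_l\|=2^{-l}$, such that $u_{l-1}-u_l$ is the sum of a vector in $W_a$ and a vector in $V_b$, both of norm at most $r2^l$. When we telescope the squares $\ip{u_l}{x}^2$, these long vectors are multiplied by the short vector $u_{l-1}+u_l$. Each scale then contributes only $O(r)$, and the remainder has size $4^{-L}$. For $N$ samples, $\poly(r\log N)$ scales suffice. The number of scales and the truncation of Gaussian tails account for the polylogarithmic loss in $\delta$.

\subsection{Preliminaries}

\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$ and $\ii=\sqrt{-1}$, and $\log$ has base $2$. For a vector, $\|x\|$ is the Euclidean norm. For a function on a Euclidean space, $\|F\|_p$ is its $L^p$ norm under the standard Gaussian, and $\bar F=F-\int F\phi$. A distribution has \emph{relative density} $F$ if its density is $F\phi$.

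The \emph{advantage} of a test is its acceptance probability in the planted case minus its acceptance probability in the null case. A test \emph{solves} Problem~\ref{prob:ngca} if its advantage is at least $1/2$. A time lower bound means that no algorithm beats it for all large $d$. As is customary, we describe reductions using real numbers, and suppress the negligible errors caused by keeping polynomially many bits.

\paragraph{Hermite Analysis}
The probabilist's Hermite polynomials are an orthogonal basis of $L^2(\cN(0,1))$, and satisfy
\begin{equation}\label{eq:gen}
e^{\ii\tau z+\tau^2/2}=\sum_{j\ge0}\frac{(\ii\tau)^j}{j!}\He_j(z).
\end{equation}
We write $f^{\ge M}$ for the orthogonal projection of $f$ onto the span of $\He_M,\He_{M+1},\dots$. If $g$ is $(M-1)$-admissible, then $g=g^{\ge M}$.

\paragraph{Background on the Source Problems}
Both of our source problems have a secret $s\in[n]^r$, shared by all samples, which marks one entry in each row of an $r\times n$ table. We always take $r\ge2$.

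\begin{problem}[$\Par(n,r,\mu)$]
The samples are tables $\chi\in\{\pm1\}^{r\times n}$. In the null case they are uniform. In the planted case they have density $1+\mu\prod_{c=1}^r\chi_{c,s_c}$ with respect to the uniform distribution.
\end{problem}

\begin{problem}[$\Rel(n,r,\varsigma)$]
The samples are tables $\theta\in\T^{r\times n}$. In the null case they are uniform. In the planted case $s$ is uniform, and all entries other than $\theta_{r,s_r}$ are independent and uniform. That entry is determined by $\sum_c\theta_{c,s_c}\equiv e \pmod 1$, for a fresh independent $e\sim\cN(0,r^2\varsigma^2)$.
\end{problem}

The next two lemmas are proved in Appendix~\ref{app} for completeness. The first is a standard search-to-decision reduction. The second is a variant of the reduction to sparse LWE in~\cite{GVV22}, which builds on work of Micciancio~\cite{Mic18}.

\begin{lemma}\label{lem:search}
Fix $r$ and $\eta$. Suppose that a test for $\Par(n,r,1-2\eta)$ runs in time $T$ and has advantage at least $1/5$ for every secret. Then the recovery problem of Hypothesis~\ref{hyp:lspn} can be solved in time $O(Tn^{3})$.
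\end{lemma}

\begin{lemma}\label{lem:rel}
Under Hypothesis~\ref{hyp:lwe} there is $c_1\in(0,1)$ such that the following holds for all large $\ell$. If $n^r\ge\ell^{10\ell}$ and $rn\le2^{c_1\ell}$, then every test for $\Rel(n,r,\ell^{-4})$ running in time $2^{c_1\ell}$ has advantage less than $1/5$.
\end{lemma}

\subsection{Prior and Related Work}

Non-Gaussian component analysis was introduced in~\cite{BKSSM06}. Its hardness under moment matching is known for SQ algorithms~\cite{DKS17,DKRS23}, low-degree tests~\cite{BBHLS21}, sum-of-squares relaxations~\cite{DKPP24} and polynomial threshold tests~\cite{DKLP25}. These results are unconditional, but each covers a restricted class of algorithms. The labeled formulation in Problem~\ref{prob:ngca} follows~\cite{DKPPS21}.

The closest reductions are those of Bruna, Regev, Song and Tang~\cite{BRST21} and of~\cite{GVV22}. Their approach has been extended to periodic neurons~\cite{SZB21} and to agnostic learning~\cite{DKR23}, and our proof of Theorem~\ref{thm:ldlr} belongs to the same line of work. Exponential lattice assumptions give thresholds near $\log\log d$ for intersections of halfspaces~\cite{Tie24} and for juntas~\cite{Var26}, in the distribution-free setting.

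Klivans and Kothari~\cite{KK14} embedded noisy sparse parities in Gaussian space to prove hardness of agnostic learning. Our conversion of signs into Gaussians (Lemma~\ref{lem:simulate}) is in the spirit of their embedding and of the rejection kernels of~\cite{BBH18}. Reductions from variants of planted clique~\cite{BB20}, and among $k$-XOR and tensor PCA problems~\cite{BH26}, explain many other computational gaps. We know of no earlier reduction that applies to a general moment-matching distribution. The new ingredients are the use of two coordinate systems and the decomposition in Theorem~\ref{thm:split}.

\section{Main Result: Proof of Theorem~\ref{thm:main}}

We prove the following reduction, and deduce Theorem~\ref{thm:main} from it at the end of the section.

\begin{theorem}[Reduction from Sparse Parity]\label{thm:reduction}
There is an absolute constant $C_0$ with the following property. Let $r,n,N\ge2$ be integers, let $\mu\in(0,1]$, and put $\Lambda=r\log N$. Consider an instance of Problem~\ref{prob:ngca} with
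\[
m\ge4r-3,\qquad d\ge n\Lambda^{C_0},\qquad \delta\le\mu\Lambda^{-C_0r}.
\]
Suppose that it can be solved with $N$ samples in time $T$. Then there is a test for $\Par(n,r,\mu)$ that uses $N$ samples, runs in time $T+\poly(N,d,\Lambda^r)$, and has advantage at least $1/5$ for every secret.
\end{theorem}

We first describe the perturbations that can be generated from a parity instance. A \emph{system} in a Euclidean space $H$ is a tuple $\cH=(H_1,\dots,H_r)$ of pairwise orthogonal subspaces. We write $H_0$ for the orthogonal complement of their sum, and $x_c$ for the projection of $x$ onto $H_c$.

\begin{definition}[Simple Functions]
A function $F:H\to\R$ is \emph{$\cH$-simple with cost $K$} if
\[
F(x)=K\cdot\E\Big[f_0(x_0)\prod_{c=1}^r\bar f_c(x_c)\Big],
\]
where the expectation is over a random tuple of functions $f_c:H_c\to[-1,1]$, $0\le c\le r$.
\end{definition}

By rescaling $f_0$, we can replace the cost by any larger number, and we can multiply $F$ by a scalar $\lambda$ at cost $|\lambda|K$. An average of simple functions of cost $K$ is simple with cost $K$. Hence a sum of $k$ of them has cost $kK$.

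\begin{lemma}\label{lem:simulate}
Let $F$ be $\cH$-simple with cost $\mu2^{-r}$. There is a randomized map from tables $\chi\in\{\pm1\}^{r\times n}$ to vectors $(x_0,(x_{c,j}))\in H_0\oplus H_1^n\oplus\dots\oplus H_r^n$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item A uniform table is mapped to a standard Gaussian.
\item A planted table with secret $s$ is mapped to a vector with relative density $1+F(x_0+x_{1,s_1}+\dots+x_{r,s_r})$.
\end{enumerate}
The map samples one tuple $(f_0,\dots,f_r)$ and evaluates these functions at $O(rn)$ points.
\end{lemma}

\begin{proof}
For any $f$ with values in $[-1,1]$, we can sample from the relative density $1+\bar f/2$ as follows. Draw independent standard Gaussians $X$ and $X'$. Output $X$ with probability $\frac12+\frac14(f(X)-f(X'))$, and output $X'$ otherwise. By symmetry, the output has relative density $2(\frac12+\frac14\bar f)$, as required.

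Now draw $(f_0,\dots,f_r)$ and a standard Gaussian $x_0\in H_0$. Put $\lambda_1=f_0(x_0)$ and $\lambda_c=1$ for $c\ge2$. Independently for each entry $(c,j)$, draw $x_{c,j}\in H_c$ by the procedure above with $f=\chi_{c,j}\lambda_cf_c$. Given the table and the tuple, the output has relative density
\[
\prod_{c,j}\Big(1+\tfrac12\chi_{c,j}\lambda_c\bar f_c(x_{c,j})\Big).
\]
Expand this product and average over $\chi$. For a uniform table, only the constant term survives. For a planted table, the term $\mu2^{-r}f_0(x_0)\prod_c\bar f_c(x_{c,s_c})$ survives as well. Its average over the tuple is $F(x_0+\sum_cx_{c,s_c})$.
\end{proof}

The main technical step is that every admissible function is close to a sum of two simple functions.

\begin{theorem}[Splitting]\label{thm:split}
There is an absolute constant $C_1$ with the following property. Let $r,N\ge2$ and $\Lambda=r\log N$. There are a Euclidean space $H$ of dimension at most $\Lambda^{C_1}$, systems $\cW=(W_1,\dots,W_r)$ and $\cV=(V_1,\dots,V_r)$ in $H$, and a unit vector $v$ orthogonal to $W_1,\dots,W_r$, such that the following holds. For every $(4r-3)$-admissible $g$, there are a $\cW$-simple function $P$ and a $\cV$-simple function $Q$, both with cost $\Lambda^{C_1r}$, such that
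\[
\big\|g(\ip{v}{\cdot})-P-Q\big\|_1\le C_1/N .
\]
The systems can be constructed, and the random tuples sampled and evaluated, using $\poly(N,\Lambda^r)$ operations and evaluations of $g$.
\end{theorem}

We prove Theorem~\ref{thm:split} in Section~\ref{sec:split}. The objects $H,\cW,\cV,v$ do not depend on $g$, which is what allows us to handle labels.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Apply Theorem~\ref{thm:split} to each $g_y$ to obtain $P_y$ and $Q_y$, and put $G_y=g_y(\ip{v}{\cdot})$. Since $\Lambda\ge2$, a large enough $C_0$ ensures that
\[
d\ge n\dim H,\qquad 2\delta\Lambda^{C_1r}\le\mu2^{-r},\qquad 4\delta\le1,\qquad C_1\delta\le1/5 .
\]
For a family $F=(F_y)$ of functions on $H$, let $\cD(F)$ be the following distribution on datasets. Draw a uniformly random linear isometry $\iota:H\to\R^d$. Then draw $N$ independent pairs $(x,y)$, where $y\sim R$ and, given $y$, the vector $x$ has relative density $1+\delta F_y(\iota^Tx)$. Thus $\cD(0)$ and $\cD(G)$ are the null and planted cases of Problem~\ref{prob:ngca}.

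We give two reductions. Each one processes the $N$ tables independently, drawing a fresh label $y\sim R$ for each table.
\begin{enumerate}[label=(\Roman*)]
\item Work in $W_0\oplus W_1^n\oplus\dots\oplus W_r^n$, and recall that $v\in W_0$. With probability $1/2$, apply Lemma~\ref{lem:simulate} with $F=-2\delta P_y$. Otherwise, ignore the table and draw a vector with relative density $1+2\delta g_y(\ip{v}{x_0})$. The latter can be done by the sampling procedure in the proof of Lemma~\ref{lem:simulate}, with $f=4\delta g_y(\ip{v}{x_0})$.
\item Work in $V_0\oplus V_1^n\oplus\dots\oplus V_r^n$, and apply Lemma~\ref{lem:simulate} with $F=\delta Q_y$.
\end{enumerate}
In both cases, pad each vector to dimension $d$ with independent standard Gaussians. Then apply one uniformly random orthogonal matrix to all $N$ vectors.

Fix the secret $s$. In either reduction, the zeroth block and the blocks $(c,s_c)$ together form an isometric copy of $H$. The rotation makes the embedding of this copy uniformly random. By Lemma~\ref{lem:simulate}, the outputs therefore have exactly the following laws:
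\[
\begin{array}{c|cc}
 & \text{uniform tables} & \text{planted tables}\\ \hline
\text{(I)} & \cD(G) & \cD(G-P)\\
\text{(II)} & \cD(0) & \cD(Q)
\end{array}
\]
Coupling the embeddings and the labels gives
\[
d_{\mathrm{TV}}\big(\cD(G-P),\cD(Q)\big)\le\frac{N\delta}2\,\sup_y\|G_y-P_y-Q_y\|_1\le\frac1{10}.
\]
Let $p(F)$ be the probability that the given algorithm accepts a dataset drawn from $\cD(F)$. By assumption, $p(G)-p(0)\ge1/2$. Our test chooses (I) or (II) by a fair coin, runs the algorithm on the output, and negates the answer if it chose (I). Its advantage is
\[
\tfrac12\big(p(G)-p(G-P)\big)+\tfrac12\big(p(Q)-p(0)\big)\ge\tfrac12\big(\tfrac12-\tfrac1{10}\big)=\tfrac15 .
\]
The running time follows from Lemma~\ref{lem:simulate} and Theorem~\ref{thm:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $r=\lfloor(m+3)/4\rfloor$ and $C=3C_0+1$. An algorithm with running time $N$ uses at most $N$ samples. In both parts below, for large $d$, we will have $\Lambda=r\log N\le(\log d)^3$, $n\le\sqrt d$ and $\mu\ge(\log d)^{-m}$. The conditions of Theorem~\ref{thm:reduction} then hold, and $\Lambda^r=d^{o(1)}$.

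(a) Suppose that the problem can be solved in time $N=\lceil d^{c'm}\rceil$. Given $n$, take $d=n^2$ and $\mu=1-2\eta$. By Theorem~\ref{thm:reduction} and Lemma~\ref{lem:search}, $r$-sparse parities can be recovered in time $n^{O(c'm+1)}$, with an absolute constant in the exponent. This contradicts Hypothesis~\ref{hyp:lspn} when $c'$ is a small constant and $m$ is large.

(b) Take $n=\lfloor\sqrt d\rfloor$ and $\ell=\lfloor r\log n/(20\log\log d)\rfloor$. For large $d$ we have $r\le\ell\le(\log d)^2$, and hence $n^r\ge\ell^{10\ell}$. Since $m=\omega(\log\log d)$, we also have $d=2^{o(\ell)}$.

Given a sample $\theta$ of $\Rel(n,r,\ell^{-4})$, replace each entry independently by a random sign with mean $\cos(2\pi\theta_{c,j})$. A uniform table yields uniform signs. In a planted table, any set of entries that omits a marked entry is jointly uniform, and each unmarked entry is independent of all the others. So the only nonempty product of signs that can have nonzero mean is the product of the marked signs. Writing each cosine as a sum of two exponentials, we find that its mean is
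\[
\mu=\E\prod_c\cos(2\pi\theta_{c,s_c})=2^{1-r}\E\cos(2\pi e)=2^{1-r}e^{-2\pi^2r^2\ell^{-8}}\ge2^{-r}.
\]
We have thus produced samples of $\Par(n,r,\mu)$.

Suppose that Problem~\ref{prob:ngca} can be solved in time $N=\lceil2^{c'\ell}\rceil$. Theorem~\ref{thm:reduction} then gives a test for $\Rel(n,r,\ell^{-4})$ with advantage $1/5$ and running time $2^{O(c'\ell)}$. For small $c'$ this contradicts Lemma~\ref{lem:rel}. Finally, $2^{c'\ell}=d^{\Omega(m/\log\log d)}$.
\end{proof}

\section{Splitting a Function of One Direction: Proof of Theorem~\ref{thm:split}}\label{sec:split}

Throughout this section, $M=4r-2$, $L\ge1$ is an integer, and $D=r^2(L+1)$. Note that $D\ge\max(M,8)$. We say that a tuple of vectors $h=(h_1,\dots,h_M)$ \emph{covers} a system $(H_1,\dots,H_r)$ if each of $H_1,\dots,H_r$ contains at least one of the vectors. The first lemma is the polynomial identity described in the overview.

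\begin{lemma}\label{lem:algebra}
There are a Euclidean space $H$ of dimension $D$, systems $\cW$ and $\cV$ in $H$, a unit vector $v$ orthogonal to $W_1,\dots,W_r$, and an explicit identity
\begin{equation}\label{eq:identity}
\ip{v}{x}^M=\sum_{\pi\in\Pi}\kappa_\pi\prod_{k=1}^M\ip{h_{\pi,k}}{x}\qquad(x\in H)
\end{equation}
with unit vectors $h_{\pi,k}$, with $|\Pi|=(2L+1)^{2r-1}$, and with $0\le\kappa_\pi\le(3r)^{2r}$. Moreover, $\Pi$ is partitioned into sets $\Pi_{\cW},\Pi_{\cV},\Pi_0$ such that $h_\pi$ covers $\cW$ for $\pi\in\Pi_{\cW}$, $h_\pi$ covers $\cV$ for $\pi\in\Pi_{\cV}$, and $\kappa_\pi\le4^{-L}(3r)^{2r}$ for $\pi\in\Pi_0$.
\end{lemma}

To pass from polynomials to admissible functions, we read \eqref{eq:identity} as an identity between differential operators. For $\xi,x\in H$, let $\psi_\xi(x)=\exp(\ii\ip{\xi}{x}+\|\xi\|^2/2)$. Let $\partial_u$ denote the derivative with respect to $\xi$ in the direction $u$. For $t\ge0$, define
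\[
\Phi_t[h_1,\dots,h_M](x)=\frac{\partial_{h_1}\cdots\partial_{h_M}\psi_\xi(x)\big|_{\xi=tv}}{e^{t^2/2}(1+t)^M}.
\]
This expression is symmetric and multilinear in $h_1,\dots,h_M$. So \eqref{eq:identity} gives
\begin{equation}\label{eq:phi}
\Phi_t[v,\dots,v]=\sum_{\pi\in\Pi}\kappa_\pi\Phi_t[h_\pi].
\end{equation}
The next lemma expresses $g$ through the left side of \eqref{eq:phi}. It is the only place where the matching of higher moments is used. The lemma after it handles the terms on the right side.

\begin{lemma}\label{lem:fourier}
Let $g$ be $(M-1)$-admissible. There is a random pair $(t,\omega)\in[0,\infty)\times\mathbb{C}$, with $|\omega|=O(4^M\log N)$, such that
\[
\Big\|g(\ip{v}{\cdot})-\E_{t,\omega}\re\big(\omega\,\Phi_t[v,\dots,v]\big)\Big\|_1=O(1/N).
\]
The pair can be sampled using $\poly(N,M)$ operations and evaluations of $g$.
\end{lemma}

\begin{lemma}\label{lem:simple}
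Let $h$ be a tuple of $M$ unit vectors and let $t\ge0$. Then $\|\Phi_t[h]\|_1\le(2D)^M$. If $h$ covers a system $\cH$ and $|\omega|\le1$, then $\re(\omega\Phi_t[h])$ is within $L^1$ distance $D^{O(r)}e^{-D/2}$ of an $\cH$-simple function with cost $D^{O(r)}$. The random tuple of this function can be sampled and evaluated in time $D^{O(r)}$.
\end{lemma}

All implied constants are absolute. We prove the three lemmas in the subsections below.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Take $L=\lceil C_2\Lambda^2\rceil$ for a large constant $C_2$, and take $H,\cW,\cV,v$ from Lemma~\ref{lem:algebra}. The quantities $|\Pi|$, $\kappa_\pi$, $|\omega|$ and $D^r$ are all at most $L^{O(r)}$, with constants that do not depend on $C_2$. Also, $e^{-D/2}\le4^{-L}$, because $D\ge4L$.

By Lemma~\ref{lem:fourier} and \eqref{eq:phi}, the function $g(\ip{v}{\cdot})$ is within $L^1$ distance $O(1/N)$ of
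\[
\E_{t,\omega}\sum_{\pi\in\Pi}\kappa_\pi\re\big(\omega\,\Phi_t[h_\pi]\big).
\]
By the first claim of Lemma~\ref{lem:simple}, the terms with $\pi\in\Pi_0$ have total $L^1$ norm at most $L^{O(r)}4^{-L}$, and we discard them. For each $\pi\in\Pi_{\cW}$, we factor out $|\omega|$ and replace the term by the $\cW$-simple function given by Lemma~\ref{lem:simple}. Summing over these $\pi$ and averaging over $(t,\omega)$ gives a $\cW$-simple function $P$ with cost $L^{O(r)}$. In the same way, $\Pi_{\cV}$ gives a $\cV$-simple function $Q$ with cost $L^{O(r)}$. The replacements add an error of $L^{O(r)}4^{-L}$.

Since $r\le\sqrt{L/C_2}$, a large enough $C_2$ gives $L^{O(r)}4^{-L}\le2^{-L}\le1/N$. To sample a tuple for $P$ or $Q$, we sample $(t,\omega)$, then a uniform index $\pi$ of the relevant type, and then a tuple from Lemma~\ref{lem:simple}, absorbing the scalar weights into $f_0$. The bounds on dimension, cost and time follow from $L=\Lambda^{O(1)}$.
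\end{proof}

\subsection{Proof of Lemma~\ref{lem:algebra}}

\paragraph{Two families with the same inner products.}
This step is a discrete version of integration by parts on a half-line. Let $e_0,\dots,e_L$ be the standard basis of $\R^{L+1}$, and put $u_l=2^{-l}e_l$ and $u_l^*=2^le_l$. For $l\in[L]$, define
\[
\Delta_l=u_{l-1}-u_l,\qquad \Sigma_l=u^*_{l-1}+u^*_l,\qquad p_l=\frac{\Delta_l-\Sigma_l}2,\qquad q_l=\frac{\Delta_l+\Sigma_l}2 .
\]
Then $p_l+q_l=\Delta_l$, and every $p_l$ is orthogonal to $e_0$. Since $\ip{u_l}{u_j^*}=\mathbf 1(l=j)$, we have
\[
\ip{\Delta_l}{\Sigma_j}=\mathbf 1(l=j+1)-\mathbf 1(l=j-1).
\]
This is antisymmetric in $l$ and $j$, so
\begin{equation}\label{eq:gram}
\ip{q_l}{q_j}-\ip{p_l}{p_j}=\tfrac12\big(\ip{\Delta_l}{\Sigma_j}+\ip{\Sigma_l}{\Delta_j}\big)=0 .
\end{equation}
Moreover, $\|p_l\|^2=\|q_l\|^2=\frac54(4^{-l}+4^{l-1})\le4^l$.

\paragraph{Orthogonal copies.}
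Let $\zeta_{ab}$, for $(a,b)\in[r]^2$, be the vertices of a centered regular simplex in $\R^{r^2-1}$. Scale them so that $\|\zeta_{ab}\|^2=r^2-1$; distinct vertices then have inner product $-1$. Let
\[
H=\R^{L+1}\oplus\big(\R^{r^2-1}\otimes\R^{L+1}\big),
\]
which has dimension $D$. Regard the vectors $u_l$ as elements of the first summand, and put $v=u_0$. Define
\[
p_{abl}=(p_l,\ \zeta_{ab}\otimes p_l),\qquad q_{abl}=(q_l,\ -\zeta_{ab}\otimes p_l).
\]
Then $p_{abl}+q_{abl}=u_{l-1}-u_l$, both vectors have norm at most $r2^l$, and $p_{abl}$ is orthogonal to $v$. If $(a,b)\ne(a',b')$, then by \eqref{eq:gram},
\[
\ip{p_{abl}}{p_{a'b'j}}=\ip{p_l}{p_j}-\ip{p_l}{p_j}=0,\qquad
\ip{q_{abl}}{q_{a'b'j}}=\ip{q_l}{q_j}-\ip{p_l}{p_j}=0 .
\]
Hence the subspaces $W_a=\mathrm{span}\{p_{abl}:b\in[r],\,l\in[L]\}$ form a system orthogonal to $v$, and the subspaces $V_b=\mathrm{span}\{q_{abl}:a\in[r],\,l\in[L]\}$ form a system.

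\paragraph{Expanding the power.}
Telescoping the differences $\ip{u_{l-1}}{x}^2-\ip{u_l}{x}^2$ gives, for every pair $(a,b)$,
\begin{equation}\label{eq:square}
\ip{v}{x}^2=\sum_{l=1}^L\ip{p_{abl}}{x}\ip{u_{l-1}+u_l}{x}+\sum_{l=1}^L\ip{q_{abl}}{x}\ip{u_{l-1}+u_l}{x}+\ip{u_L}{x}^2 .
\end{equation}
Call the summands $p$-terms, $q$-terms and the remainder. After all vectors are normalized, each $p$-term and each $q$-term has coefficient at most $r2^l\cdot\sqrt5\,2^{-l}\le3r$. The remainder has coefficient $4^{-L}$.

Write $\ip{v}{x}^M$ as a product of $2r-1$ squares, and expand them one after another. On a branch of the expansion that has so far chosen $i$ $p$-terms and $j$ $q$-terms, expand the next square by \eqref{eq:square} with $a=\min(i+1,r)$ and $b=\min(j+1,r)$. This produces an identity of the form \eqref{eq:identity}, with $(2L+1)^{2r-1}$ terms and coefficients at most $(3r)^{2r}$.

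Let $\Pi_0$ consist of the branches that choose a remainder at some step. Their coefficients are at most $4^{-L}(3r)^{2r}$. Every other branch chooses at least $r$ $p$-terms or at least $r$ $q$-terms. In the first case, its first $r$ $p$-terms supply vectors from $W_1,\dots,W_r$, in this order, and we put the branch in $\Pi_{\cW}$. In the second case it covers $\cV$ for the same reason, and we put it in $\Pi_{\cV}$. \qed

\subsection{Proof of Lemma~\ref{lem:fourier}}

\paragraph{Fourier approximation.}
Let $J=N^3$ and $B=\ln J$. Divide $[-B,B)$ into $J$ equal intervals, and let $\tilde g$ be the step function that agrees with $g$ at their left endpoints. Since $g$ has total variation at most $1$, we have $\int_{-B}^B|g-\tilde g|^2\le2B/J$.

The periodic extension of $\tilde g$ has variation at most $2$ per period. So its Fourier coefficient $c_j$ at frequency $\tau_j=\pi j/B$ satisfies $|c_j|\le1/(\pi|j|)$ for $j\ne0$, and $|c_0|\le1$. These coefficients can be computed from $J$ values of $g$. Put $S(z)=\sum_{|j|\le J}c_je^{\ii\tau_jz}$. Parseval's identity gives $\int_{-B}^B|\tilde g-S|^2=O(B/J)$, and $|S|=O(B)$ on all of $\R$. Therefore
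\[
\|g-S\|_2^2=O\big(B/J+B^2e^{-B^2/2}\big)=O(N^{-2}).
\]
Because $g=g^{\ge M}$ and projections are contractions, we obtain
\begin{equation}\label{eq:trig}
\|g-S^{\ge M}\|_1\le\|g-S^{\ge M}\|_2=O(1/N),\qquad\text{where}\quad S^{\ge M}=2\re\sum_{j=1}^Jc_j\,(e^{\ii\tau_jz})^{\ge M}.
\end{equation}

\paragraph{A single frequency.}
Fix $\tau>0$ and put $z=\ip{v}{x}$. By \eqref{eq:gen}, $e^{\tau^2/2}(e^{\ii\tau z})^{\ge M}$ is the value at $t=\tau$ of the function $t\mapsto\psi_{tv}(x)$ minus its Taylor polynomial of degree $M-1$ at $0$. The integral form of the Taylor remainder gives
\[
(e^{\ii\tau z})^{\ge M}=\int_0^\tau\frac{u^{M-1}}{(M-1)!}\,e^{(t^2-\tau^2)/2}(1+t)^M\,\Phi_t[v,\dots,v](x)\,\mathrm du,\qquad t=\tau-u .
\]
Compare the weight in this integral with the Gamma density $\lambda^Mu^{M-1}e^{-\lambda u}/(M-1)!$, where $\lambda=(1+\tau)/4$. Since $t^2-\tau^2=-u(\tau+t)\le-u\tau$, their ratio on $[0,\tau]$ is
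\[
w_\tau(u)=\Big(\frac{1+t}{\lambda}\Big)^Me^{\lambda u+(t^2-\tau^2)/2}\le4^Me^{u(1-\tau)/4}\le4^Me^{1/16}.
\]
Set $w_\tau(u)=0$ for $u>\tau$, and $t=\max(\tau-u,0)$. For $u$ drawn from the Gamma distribution, we then have
\[
(e^{\ii\tau z})^{\ge M}=\E_u\big[w_\tau(u)\,\Phi_t[v,\dots,v](x)\big].
\]

To finish, choose $j\in[J]$ with probability $\nu_j$ proportional to $1/j$. Draw $u$ and $t$ as above with $\tau=\tau_j$, and set $\omega=2c_jw_{\tau_j}(u)/\nu_j$. Then $|\omega|=O(4^M\log J)$, and the lemma follows from \eqref{eq:trig}. \qed

\subsection{Proof of Lemma~\ref{lem:simple}}

\paragraph{Bounds on derivatives.}
We have $\partial_u\psi_\xi(x)=(\ip{u}{\xi}+\ii\ip{u}{x})\psi_\xi(x)$. By the product rule, $\partial_{h_1}\cdots\partial_{h_k}\psi_\xi(x)$ equals $\psi_\xi(x)$ times a sum over the partial matchings of $[k]$. In this sum, a matched pair $\{i,j\}$ contributes a factor $\ip{h_i}{h_j}$, and an unmatched index $j$ contributes $\ip{h_j}{\xi}+\ii\ip{h_j}{x}$. Each index has fewer than $k$ possible partners. So for directions of norm at most $1$,
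\begin{equation}\label{eq:deriv}
|\partial_{h_1}\cdots\partial_{h_k}\psi_\xi(x)|\le e^{\|\xi\|^2/2}(\|x\|+\|\xi\|+k)^k .
\end{equation}
The Gaussian mean of $\psi_\xi$ is $1$ for every $\xi$. Hence every derivative of positive order has mean zero.

For a standard Gaussian $X$ in dimension at most $D$, we have
\begin{equation}\label{eq:tails}
\big(\E(\|X\|+M)^{2M}\big)^{1/(2M)}\le\sqrt{D+2M}+M\le2D,\qquad \pr[\|X\|>D]\le e^{-(D-\sqrt D)^2/2}\le e^{-D}.
\end{equation}
By \eqref{eq:deriv}, $|\Phi_t[h](x)|\le(\|x\|+M)^M$. Together with \eqref{eq:tails}, this proves the first claim.

\paragraph{Factoring over the system.}
We have $\psi_\xi(x)=\prod_{c=0}^r\psi_{\xi_c}(x_c)$. Write each $h_k$ as the sum of its projections onto $H_0,\dots,H_r$. This expresses $\Phi_t[h](x)$ as a sum of $(r+1)^M$ products $\prod_{c=0}^r\varphi_c(x_c)$, one for each assignment of the $M$ derivatives to the subspaces. Here $\varphi_c$ is a derivative of $\psi_{\xi_c}$ of some order $m_c$, evaluated at $\xi=tv$ and divided by $e^{\|\xi_c\|^2/2}(1+t)^{m_c}$. The orders satisfy $\sum_cm_c=M$. Since $\|\xi_c\|\le t$, \eqref{eq:deriv} gives
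\begin{equation}\label{eq:factor}
|\varphi_c(x_c)|\le(\|x_c\|+M)^{m_c}.
\end{equation}
Suppose that $m_c=0$ for some $c\ge1$. Because $h$ covers $\cH$, some $h_k\in H_c$ has then been projected onto a different subspace, and the product is zero. So in every nonzero product, $\varphi_1,\dots,\varphi_r$ have mean zero.

Absorb $\omega$ into $\varphi_0$, and split each factor into its real and imaginary parts. Then $\re(\omega\Phi_t[h])$ becomes a sum of at most $2^{r+1}(r+1)^M$ products of real functions. These functions still satisfy \eqref{eq:factor}, and still have mean zero for $c\ge1$.

\paragraph{Truncation.}
Fix one of these products. Put $\hat\varphi_c=\varphi_c/(2D)^{m_c}$ and $f_c=\hat\varphi_c\cdot\mathbf 1(\|x_c\|\le D)$. By \eqref{eq:factor} and \eqref{eq:tails}, $|f_c|\le1$ and $\|\hat\varphi_c\|_2\le1$. The Cauchy--Schwarz inequality gives $\|\hat\varphi_c-f_c\|_1\le e^{-D/2}$. For $c\ge1$ the function $\hat\varphi_c$ has mean zero, so also $\|\hat\varphi_c-\bar f_c\|_1\le2e^{-D/2}$.

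The projections $x_0,\dots,x_r$ are independent, and all these factors have $L^1$ norm at most $2$. Replacing the factors one at a time yields
\[
\Big\|\prod_{c=0}^r\varphi_c-(2D)^Mf_0\prod_{c=1}^r\bar f_c\Big\|_1\le(2D)^M(r+1)2^{r+1}e^{-D/2}.
\]
The function $(2D)^Mf_0\prod_c\bar f_c$ is $\cH$-simple with cost $(2D)^M$. Summing over the $D^{O(r)}$ products gives the claimed error and cost. Each $f_c$ is an explicit sum over at most $M^M$ partial matchings, which gives the claimed running time. \qed

\section{Hardness of Learning Gaussian Mixtures and Single-Index Models}

\subsection{Proof of Corollary~\ref{cor:gmm}}

Let $m=2k-3$. Gauss--Hermite quadrature gives a random variable $\Theta$ that matches $m$ moments with $\cN(0,1)$ and is supported on the zeros $t_1,\dots,t_{k-1}$ of $\He_{k-1}$. These zeros lie in $[-2\sqrt k,2\sqrt k]$ (see~\cite{Sze39}). As in~\cite{DKS17}, let $A$ be the law of $\rho\Theta+\sigma Z$, where $Z\sim\cN(0,1)$ is independent of $\Theta$ and $\rho=\sqrt{1-\sigma^2}$. We take $\sigma=1/(100k)$. Then $A$ is a mixture of $k-1$ Gaussians, and it also matches $m$ moments with $\cN(0,1)$.

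The ratio of the density of $\cN(\rho t_j,\sigma^2)$ to $\phi$ is unimodal, with maximum $e^{t_j^2/2}/\sigma\le100ke^{2k}$. So $g=(A/\phi-1)/B$ is $m$-admissible for $B=200ke^{2k}$. The intervals $[\rho t_j-3\sigma,\rho t_j+3\sigma]$ together have probability at least $0.99$ under $A$ and at most $0.03$ under $\cN(0,1)$. Hence $d_{\mathrm{TV}}(A,\cN(0,1))\ge0.9$.

Consider Problem~\ref{prob:ngca} with this $g$ and with $\delta=(\log d)^{-Cm}$. For each $v$, the planted distribution is a mixture of $k$ Gaussians, at total variation distance at least $0.9\,\delta/B$ from $\cN(0,I_d)$. Take $C'=2C+1$. For large $d$, this distance is at least $9\eps$.

Run the learner to obtain a density $h$. With probability $0.9$, the quantity
\[
d_{\mathrm{TV}}(h,\phi)=\E_{x\sim\cN(0,I_d)}\max\big(0,\,1-h(x)/\phi(x)\big)
\]
is at most $\eps$ in the null case and at least $8\eps$ in the planted case. We can estimate it to within $\eps$, with probability $0.95$, from $O(1/\eps^2)=d^{o(1)}$ evaluations of $h$. Accepting when the estimate exceeds $4\eps$ solves Problem~\ref{prob:ngca}. Both parts now follow from Theorem~\ref{thm:main}. \qed

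\subsection{Proof of Corollary~\ref{cor:sim}}

Let $R$ be the law of the label, and let $\delta'=(\log d)^{-Ck}$. By the definition of the generative exponent, the functions $g_y=(p_y/R(y)-1)/B$ are $(k-1)$-admissible for a suitable constant $B$. After the labels are resampled, $x$ given $y$ has relative density $1+\delta'Bg_y(\ip{v}{x})$. For large $d$ we have $\delta'B\le(\log d)^{-C(k-1)}$, so Theorem~\ref{thm:main}(a) applies.

It remains to turn an estimator into a test. Let $\lambda(y)=\E[\He_k(\ip{v}{x})\mid y]$, computed in the original model. Given $\hat v$, consider the statistic $\lambda(y)\He_k(\ip{\hat v}{x})$ on a fresh sample. Its variance is $O(1)$. Its mean is $0$ in the null case and $\delta'\ip{\hat v}{v}^k\E_{y\sim R}[\lambda(y)^2]$ in the planted case. If $|\ip{\hat v}{v}|\ge1/2$, the average over $O(1/\delta'^2)$ fresh samples distinguishes the two cases with probability $0.95$. \qed

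\section{Hardness of List-Decodable Regression: Proof of Theorem~\ref{thm:ldlr}}

A sample of the relation problem can be converted into a Gaussian vector together with a noisy linear function of it, known only modulo $1$. This is the approach of~\cite{BRST21,GVV22}. We guess the missing integer part, and treat each wrong guess as an outlier.

\begin{lemma}\label{lem:regression}
Let $d\ge rn$, $\gamma=\sqrt{\log r}$ and $J=\lceil2\gamma\sqrt{r\ell}\rceil$. Suppose that $\alpha\le1/(4J)$ and that $\sigma:=\varsigma\sqrt r/\gamma\le1$. There is an efficient randomized map from samples of $\Rel(n,r,\varsigma)$ to pairs $(x,y)\in\R^d\times\R$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item In the null case, $x\sim\cN(0,I_d)$ independently of $y$.
\item In the planted case, the law of $(x,y)$ given the secret is within total variation distance $2e^{-\ell}$ of a mixture $\alpha D_\beta+(1-\alpha)D'$, where $\beta$ is a unit vector determined by the secret.
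\end{enumerate}
\end{lemma}

\begin{proof}
Draw $b\in[0,1)$ uniformly, add it to every entry of the first row, and call the new table $\theta$. In the null case, $(\theta,b)$ is uniform. In the planted case, $\theta$ is uniform and independent of $e$, and $b\equiv\sum_c\theta_{c,s_c}-e\pmod1$.

For $Z\sim\cN(0,1)$, the density of $\gamma Z\bmod1$ is
\[
w(t)=1+2\sum_{j\ge1}e^{-2\pi^2\gamma^2j^2}\cos(2\pi jt)\le1+\frac1{2r}.
\]
Put $p=1-1/(2r)$, so that $pw\le1$. Treat the entries independently. With probability $p\,w(\theta_{c,j})$, call the entry \emph{faithful}, and draw $x_{c,j}$ from the law of $Z$ conditioned on $\gamma Z\equiv\theta_{c,j}\pmod1$. Otherwise draw $x_{c,j}\sim\cN(0,1)$. Since $\theta_{c,j}$ is uniform, the entry is faithful with probability $p$, and $x_{c,j}$ is standard Gaussian conditionally on either outcome. Pad $x$ to dimension $d$ with independent standard Gaussians. Finally, output the label $y=(b+k)/(\gamma\sqrt r)$, where $k$ is uniform in $\{-J,\dots,J-1\}$. Property~(i) is immediate.

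For (ii), let $\beta$ have entries $1/\sqrt r$ at the positions $(c,s_c)$ and zeros elsewhere. Put $y^*=\ip{\beta}{x}-e/(\gamma\sqrt r)$, so that $(x,y^*)\sim D_\beta$. All marked entries are faithful with probability $p^r\ge1/2$, independently of $(x,e)$. In that event, $b\equiv\gamma\sqrt r\,y^*\pmod1$. If moreover $|y^*|<2\sqrt\ell$, then exactly one of the $2J$ values of $k$ gives $y=y^*$.

The law of $(x,y)$ is therefore the restriction of $\alpha D_\beta$ to $\{|y|<2\sqrt\ell\}$, plus a nonnegative measure. Let $D'$ be the normalization of that measure. The distance to $\alpha D_\beta+(1-\alpha)D'$ is at most $\pr[|y^*|\ge2\sqrt\ell]$. This is at most $2e^{-\ell}$, because $y^*$ has variance at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ldlr}]
For a small constant $c_0>0$, take
\[
n=\lfloor\sqrt d\rfloor,\qquad \ell=\Big\lfloor\frac{c_0\sqrt{\log d}}{\alpha\log(1/\alpha)}\Big\rfloor,\qquad r=\Big\lceil\frac{10\,\ell\log\ell}{\log n}\Big\rceil,\qquad\varsigma=\ell^{-4}.
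\]
Then $n^r\ge\ell^{10\ell}$. For large $d$, the range of $\alpha$ gives $\ell=\omega(\log d)$, $\ell\le d^{1/3}$ and $\alpha^{-0.9}\le\ell\le\alpha^{-2}$. It follows that $r=O(\ell)$, that $rn\le d=2^{o(\ell)}$, and that $\sigma=O(\ell^{-3.5})\le\alpha^2$. Moreover,
\[
J=O\big(\sqrt{\ell\,r\log r}\big)=O\Big(\frac{\ell\log(1/\alpha)}{\sqrt{\log d}}\Big)=O(c_0/\alpha),
\]
so $\alpha\le1/(4J)$ when $c_0$ is small. Thus Lemmas~\ref{lem:rel} and~\ref{lem:regression} apply.

Suppose that the algorithm runs in time $T\le2^{c'\ell}$ for a small constant $c'$. We obtain a test by the two-run argument of~\cite{DKPPS21}. Generate two datasets of $T$ pairs each by Lemma~\ref{lem:regression}. Apply a uniformly random orthogonal matrix $U$ to the covariates of the second dataset, and run the algorithm on both. Accept if there are $w$ in the first list and $w'$ in the second, both of norm at least $3/4$, with $\|w-U^Tw'\|\le1/2$.

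In the planted case, with probability at least $0.8-4Te^{-\ell}$, the two lists contain vectors within $1/4$ of $\beta$ and of $U\beta$ respectively. The test then accepts. In the null case, both lists are independent of $U$. Each of the at most $T^2$ pairs then passes with probability $e^{-\Omega(d)}$, by concentration on the sphere, so the test accepts with probability $o(1)$. The test has advantage $0.8-o(1)$ and runs in time $\poly(T,d)$. For small $c'$, this contradicts Lemma~\ref{lem:rel}.
\end{proof}

\appendix

\section{Additional Technical Facts}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
Pad the examples with uniform dummy coordinates so that there are $rn$ variables. Arrange the variables in an $r\times n$ table at random, using the same arrangement for all examples. With probability $n^r/\binom{rn}{r}\ge e^{-r}$, the set $S$ has exactly one element $(c,s_c)$ in each row. Suppose that this happens. An example $(a,b)$ has density $1+(1-2\eta)\,b\prod_{j\in S}a_j$ with respect to the uniform distribution. Multiplying the first row by $b$ therefore gives a planted sample of $\Par(n,r,1-2\eta)$.

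Now replace the entry $(c,j)$ of every sample by a fresh uniform sign. The tables become uniform if $j=s_c$, and their law is unchanged otherwise. Using $O(\log n)$ runs of the test for each entry, estimate all the resulting acceptance probabilities to within $1/20$. With high probability, the smallest estimate in row $c$ is at $j=s_c$. Repeat with $O(e^r)$ arrangements, and return the candidate set whose parity agrees best with $O(\log n)$ fresh examples. For fixed $r$ and $\eta$, the total time is $O(Tn^3)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rel}]
Let $q=\ell^5$ and $\varsigma=\ell^{-4}$. In LWE with $k$ secrets, each sample consists of one vector $a$ and its noisy inner products with $k$ independent uniform secrets. By replacing one coordinate at a time, a test with advantage $\eps$ for this problem gives a test with advantage $\eps/k$ for LWE.

For a table $U=(u_{c,j})$ of vectors in $\Z_q^\ell$, let $\mathcal L(U)$ be the law of the table $\theta_{c,j}=\ip{a}{u_{c,j}}/q+e_{c,j}\bmod1$. Here $a$ is uniform, and the $e_{c,j}\sim\cN(0,r\varsigma^2)$ are independent. Consider four ways to generate the samples.
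\begin{enumerate}
\item Uniform tables.
\item Samples from $\mathcal L(U)$, where $U$ is uniform.
\item Samples from $\mathcal L(U)$, where $s$ is uniform and $U$ is uniform subject to $\sum_cu_{c,s_c}=0$.
\item Planted samples of $\Rel(n,r,\varsigma)$.
\end{enumerate}

Cases 1 and 2 are obtained from uniform samples and from LWE samples with $rn$ secrets, respectively, by adding independent noise of variance $(r-1)\varsigma^2$ to every entry.

To compare Cases 2 and 3, note that the likelihood ratio of the two laws of $U$ is
\[
q^\ell n^{-r}\cdot\Big|\Big\{s\in[n]^r:\sum_cu_{c,s_c}=0\Big\}\Big| .
\]
For uniform $U$, the events counted here have probability $q^{-\ell}$ and are pairwise independent. So the ratio has variance at most $q^\ell/n^r\le q^{-\ell}$. The two cases are therefore within total variation distance $q^{-\ell/2}$.

In Case 3, the sum $e=\sum_ce_{c,s_c}$ has law $\cN(0,r^2\varsigma^2)$, and $\sum_c\theta_{c,s_c}\equiv e\pmod1$. The vectors $u_{c,j}$ with $(c,j)\ne(r,s_r)$ are independent and uniform. Given $e$, the vector $(e_{c,s_c})_{c<r}$ is Gaussian with mean $(e/r)\mathbf 1$ and covariance
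\[
\varsigma^2\big(rI_{r-1}-\mathbf 1\mathbf 1^T\big)\succeq\varsigma^2I_{r-1}.
\]
We can therefore generate Case 3 from LWE samples with $rn-1$ secrets. Choose $s$ once. For each sample, draw $e$, add Gaussian noise to reach the required conditional mean and covariance, and set $\theta_{r,s_r}=e-\sum_{c<r}\theta_{c,s_c}$. The same procedure maps uniform samples to Case 4.

A test with advantage $1/5$ between Cases 1 and 4 thus yields a test for LWE with advantage $\Omega(1/(rn))$. If the first test runs in time $2^{c_1\ell}$, the second runs in time $2^{O(c_1\ell)}$. For small $c_1$, this contradicts Hypothesis~\ref{hyp:lwe}.
\end{proof}

\end{document}
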